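# Finite-time blowup for incompressible viscoelastic and Oldroyd-B fluids in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct finite-energy solutions of the unforced Hookean viscoelastic system on $\mathbb R^3$, and of the Oldroyd-B system with any relaxation time, that blow up in finite time. The data are compactly supported perturbations of equilibrium and satisfy all the physical constraints. They lie in a subcritical Hölder class in which the equations are locally well posed.

## 1. Introduction

We study on $\mathbb R^3$ the system
$$
\begin{aligned}
&\partial_tu+u\cdot\nabla u+\nabla p=\Delta u+\operatorname{div}\sigma,\qquad \operatorname{div}u=0,\\
&\partial_t\sigma+u\cdot\nabla\sigma=\nabla u\,\sigma+\sigma\nabla u^T+\lambda(I-\sigma).
\end{aligned}\tag{1.1}
$$
Any positive viscosity and elastic modulus can be scaled to 1. For $\lambda>0$ this is the Oldroyd-B model. For $\lambda=0$ and $\sigma=FF^T$, with $\partial_tF+u\cdot\nabla F=\nabla uF$, it is the Hookean viscoelastic system.

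**Previous results.** Global solutions near equilibrium were constructed in Sobolev spaces by Lin–Liu–Zhang, Chen–Zhang and Lei–Liu–Zhou [1–3], and in critical Besov spaces by Chemin–Masmoudi, Qian and Zhang–Fang [4–6]. Wang–Xin–Yang–Yuan [7] allow large velocity oscillations. For large data there are continuation criteria [4, 7, 8], and Constantin and Constantin–La proved local well-posedness in Hölder spaces [9, 10]. Large-data global well-posedness is recorded as open in [7, 8].

Earlier blowup examples have infinite energy [11] or use another constitutive law with a stress of negative trace [12]. The singularities found for Euler [13–15] and for forced Navier–Stokes [16] do not give solutions of (1.1).

**Theorem.** *Let $\lambda\ge0$. There exist $\alpha>0$, $T^*<\infty$, a divergence-free $u_0\in C_c^{1,\alpha}$ and a uniformly positive definite $\sigma_0\in I+C_c^\alpha$, both smooth away from the origin, with the following properties.*

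1. *System (1.1) has a solution on $[0,T^*)$ with $\nabla u,p,\sigma\in C^\alpha([0,T']\times\mathbb R^3)$ and $u,\sigma-I\in L^\infty(0,T';L^2)$ for every $T'<T^*$. It is unique in this class.*
2. *The velocity is bounded on $[0,T^*)\times\mathbb R^3$, but*
$$|\nabla u(t,0)|\asymp (T^*-t)^{-1},\qquad |\sigma(t,0)|\gtrsim (T^*-t)^{-1/2}.$$
3. *If $\lambda=0$, then $\sigma=FF^T$ with $F=\nabla\phi\circ\phi^{-1}$, where $\phi(t,\cdot)$ is a volume-preserving $C^{1,\alpha}$ diffeomorphism transported by $u$.*

By (3), all the structural constraints of [6] hold. The data also belong to every space used in [6, Theorem 1.2] when $p_1>3/\alpha$ and $-1<s<\alpha-1$. So they satisfy every hypothesis of that theorem except smallness. The exponent $\alpha$ is small, and we do not settle the problem for $C^\infty$ data or in two dimensions.

**Mechanism.** We place weak patches of rank-one stress at widely separated scales. Once stretched enough, each patch strains all the smaller ones, and the strain accelerates (Section 6). Hölder data cannot contain such patches at all scales, so the flow must create them. We steer the strain at the origin so that it compresses the three axes in turn. At each change of axis, a tiny oscillation in the data tilts the stretched material. Later stretching turns this tilt into the next patches (Section 5).

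The dominance of the strain generated by many outer scales is Elgindi's idea [13]. The layered construction follows Córdoba, Martínez-Zoroa and Zheng [14], and induction through exact solutions is used in [15]. Lagrangian comparison of solutions comes from [9]. Producing a nonnegative mean stress from oscillations is familiar from laminates and convex integration.

## 2. Smooth solutions

We describe a flow by volume-preserving diffeomorphisms $\phi(t,\cdot)$ with $\partial_t\phi=u\circ\phi$. The map $\phi(0)$ need not be the identity. From now on $F=\nabla\phi$. The stress equation is equivalent to
$$\sigma\circ\phi=FSF^T,\qquad S=e^{-\lambda t}S_0+\lambda\int_0^te^{-\lambda(t-t')}(F^TF)^{-1}dt'.\tag{2.1}$$
We always have $t\le1$ and $S_0\ge I$, with $S_0=I$ if $\lambda=0$. Hence $|F|^2\le C|\sigma\circ\phi|$. The functions $u_0$, $\phi(0)-\mathrm{id}$ and $S_0-I$ are supported in the unit ball. Put
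$$\mathcal U=\big((u,\nabla u,p,\sigma)\circ\phi,\;F\big),\qquad \mathcal N_J=\|(u,\sigma-I,F\circ\phi^{-1}-I)\|_{H^J}.$$
For a large parameter $\ell$, call a flow *controlled* if there is a continuous nondecreasing $M\ge1+\lambda$ with
$$\|u\|_\infty\le C,\qquad \|(\nabla u,p,\sigma)\|_\infty\le M(t),\qquad \int_0^TM\,dt+\log M(T)\le C\ell .$$

**Lemma 1.** *For a controlled smooth solution, $\mathcal N_J(t)\le e^{C\ell}\mathcal N_J(0)$ for each $J\ge0$, and the solution continues beyond $T$.*

*Proof.* Let $\mathcal E=\|u\|_{H^J}^2+M^{-1}\|\sigma-I\|_{H^J}^2+\|F\circ\phi^{-1}-I\|_{H^J}^2$. The Moser and commutator estimates give
$$\dot{\mathcal E}+2\|\nabla u\|_{H^J}^2\le CM\mathcal E+C(M\mathcal E)^{1/2}\|\nabla u\|_{H^J}.$$
Apply Gronwall's inequality and the local theory in $H^J$. ∎

The stability constant in the next lemma depends only weakly on the frequency $L$.

**Lemma 2.** *Fix $J\ge10$ and $q\ge100$, and let $T$ be bounded below. Suppose a smooth controlled flow $(\bar\phi,\bar\sigma,\bar p)$ satisfies (2.1) exactly, and satisfies the momentum equation with an error $\operatorname{div}\mathsf E$. Assume $L\ge e^\ell$, $\mathcal N_J(0)\le L^J$ and $\operatorname{Lip}_{t,X}\bar{\mathcal U}\le L^{10}$. There is $C$, independent of $\ell$ and $L$, such that if*
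$$\varepsilon:=\|\mathsf E\|_{L^\infty L^q}\le e^{-C\ell}L^{-200/q},$$
*then the exact solution with the same data exists on $[0,T]$, and*
$$\|\mathcal U-\bar{\mathcal U}\|_\infty\le e^{-\ell},\qquad \operatorname{Lip}\mathcal U\le e^{C\ell}L^{10}.$$

*Proof.* Set
$$\Psi=\phi\circ\bar\phi^{-1},\quad Z=\nabla\Psi-I,\quad w=u\circ\Psi-\bar u,\quad \tilde\sigma=\sigma\circ\Psi-\bar\sigma,\quad \pi=p\circ\Psi-\bar p.$$
Work on an interval where $|Z|\le\frac12$ and $|\mathcal U-\bar{\mathcal U}|\le1$. There the Lipschitz bound follows from Lemma 1, interpolation and the equations.

We have $(\nabla u)\circ\Psi-\nabla\bar u=\nabla w-((\nabla u)\circ\Psi)Z$. With $\bar D=\partial_t+\bar u\cdot\nabla$, the Piola identity gives
$$\bar DZ=\nabla w-Z\nabla\bar u,\qquad |\bar D\tilde\sigma|\le CM(|\tilde\sigma|+|\nabla w|+M|Z|),\qquad |\operatorname{div}w|\le CM|Z|,$$
$$\partial_tw-\Delta w+\nabla\pi=\operatorname{div}H,\qquad |H|\le C(M|Z|+|\tilde\sigma|+|w|+|\mathsf E|).$$
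The field $(I+Z)^{-1}u\circ\Psi$ is divergence free. So the gradient part of $w$ has $L^q$ norm at most $C\|Z\|_q$, and its gradient has norm at most $CM\|Z\|_q$.

The solenoidal part of $w$ solves a heat equation. Its $L^\infty L^q$ norm, and by maximal regularity the $L^qL^q$ norm of its gradient, are at most $C\|H\|_{L^qL^q}$. Gronwall's inequality removes the term $|w|$ from the bound for $H$.

Put $y=\|Z\|_q+M^{-1}\|\tilde\sigma\|_q$ and $f=My+\|\nabla w\|_q$. We obtain
$$y(t)\le C\int_0^tf,\qquad \|f\|_{L^q(0,t)}\le C\|My\|_{L^q(0,t)}+C\varepsilon .$$
Split $[0,T]$ into $O(\ell)$ intervals on which $M$ at most doubles and $\int M$ is small. By Hölder's inequality, $M^{1-1/q}y+\|f\|_{L^q(0,t)}+\varepsilon$ grows by a bounded factor on each. Hence
$$\sup y+\|f\|_{L^q}\le e^{C\ell}\varepsilon.\tag{2.2}$$
Now use $\|g\|_\infty\lesssim\|g\|_{L^q_{t,X}}^{q/(q+4)}\|g\|_{W^{1,\infty}}^{4/(q+4)}$. It bounds $Z$ and all components of $\mathcal U-\bar{\mathcal U}$ except the pressure by $e^{-C'\ell}L^{-1/q}$, with $C'$ as large as we wish.

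Let $\mathcal P=\Delta^{-1}\operatorname{div}\operatorname{div}$ and $g=\sigma-I-u\otimes u$. Then
$$\pi=[(\mathcal Pg)\circ\Psi-\mathcal P(g\circ\Psi)]+\mathcal P(g\circ\Psi-\bar g-\mathsf E).$$
The last term is at most $e^{C\ell}\varepsilon$ in $L^q$. In the bracket the two kernels differ by $O(\|Z\|_\infty|x-y|^{-3})$. Use the Lipschitz bound for $g$ at distances below $L^{-C}$, and its $L^2$ bound at distances above $L^C$. The bracket is then at most $CM\|Z\|_\infty\log L+L^{-3}$. Interpolating as before bounds $\pi$ and closes the continuity argument. ∎

Estimate (2.2) uses no higher derivatives. With $\varepsilon=0$ it proves the uniqueness claimed in the Theorem.

## 3. The induction

Fix a large integer $Q$ and put
$$\delta=\frac{13}{4Q^2},\qquad \kappa=Q^{-5},\qquad a(s)=e^{(2-\delta)s},\qquad s_n=Q^n\quad(n\in\mathbb Z).$$
Then choose small constants $c,\omega,\beta,h$, in this order, and finally a large integer $N$. Let $\ell_j=Q^{N+j/Q^7}$, so that $\ell_{j+1}=(1+\gamma)\ell_j$ with $\gamma\le Q^{-6}$. Constants never depend on $j$, and in Sections 4–6 they do not depend on $N$. The symbol $o(\cdot)$ refers to $N\to\infty$.

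### The path

Let $\mathfrak h$ be the plane of traceless diagonal matrices, with $|U|^2=\frac16\sum U_i^2$. On *side* $n$, meaning $[s_n,s_{n+1}]$, call the axis $e_i$ with $i\equiv-n \pmod 3$ *compressed*. Define a unit-speed path $\Gamma$ in $\mathfrak h$ by $\Gamma(0)=0$, with $\Gamma_i'=-2$ for the compressed axis and $\Gamma'_i=1$ for the other two.

For $n\ge N$, smooth the corner at $s_n$ by turning $\Gamma'$ through $120^\circ$ on the *bend* $[s_n,s_n+3/\omega]$, with curvature at most $\omega$. This changes $\Gamma(s)$ by $o(s)$. Let $\mathsf t(s)$ and $\mathsf n(s)$ be the unit tangent and normal.

All our flows commute with the three coordinate reflections. Thus $F(t,0)=D(t)=e^{A(t)}$ with $A(t)\in\mathfrak h$, and $\nabla u(t,0)=\dot A$. Write
$$A=\Gamma(\tau)+z\,\mathsf n(\tau).$$
We call $\tau(t)$ the *clock*, and $a$ without an argument means $a(\tau)$. The *defect at level* $\ell$ is
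$$\mathfrak e=\frac{|z|}c+4\Big|\frac{\dot\tau}{a(\tau\wedge\ell)}-1\Big|+\frac{|\dot z|}{c^2a(\tau\wedge\ell)}.$$

A *stage* of level $\ell$ and frequency $L$ is a smooth solution on $[0,T]$ with the following properties. The constants $J$ and $C_0$ are fixed in Section 7.

- **(H1)** $\mathcal N_J(0)\le L^J$. For $|X|\le1/L$ we have $\phi(0,X)=e^{\Gamma(\ell_0)}X$ and $S_0=I$.
- **(H2)** $\tau(T)=\ell+3$ and $\mathfrak e\le1-1/\ell$. Moreover $\mathfrak e\le\sqrt c$ when $\tau\ge\ell-\sqrt\ell$.
- **(H3)** It is controlled, with $\|u\|_\infty\le C_0-1/\ell$, $\int_0^TM\le C_0\ell$ and $M(T)\le C_0a(\ell)$.

**Proposition 3.** *There are stages of every level $\ell_j$, $j\ge1$, with decreasing times $T_j$ and $\operatorname{Lip}\mathcal U_j\le e^{C\ell_j}$. The data of stages $j$ and $j+1$ agree outside $B(0,e^{-\ell_j})$. For each fixed $\bar\tau$ and all large $j$,*
$$|\mathcal U_{j+1}-\mathcal U_j|\le C(\bar\tau)e^{-\kappa\ell_j/2}\quad\text{while }\tau_j\le\bar\tau.\tag{3.1}$$

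*Proof of the Theorem.* By (H2), $T_j-t\asymp1/a(\tau_j(t))$ while $\tau_j\le\ell_j$. So $T^*=\lim T_j>0$, and the clocks are uniformly bounded on $[0,T']$ for each $T'<T^*$.

Interpolate (3.1) with the Lipschitz bound. Then $\mathcal U_j$ converges in $C^\alpha([0,T']\times\mathbb R^3)$ for some $\alpha>0$ independent of $T'$. The limit solves (1.1), has bounded velocity and satisfies (2.1). The $L^2$ bounds follow from the proof of Lemma 1 with $J=0$.

Finally $|\dot A_j|\asymp a(\tau_j)$, and $\max_i\Gamma_i(s)\ge(1-4/Q)s$. These give the two rates. ∎

### The stress at the origin

For a stage, let $\sigma^c(t)=\sigma(t,0)$ and $m=|\sigma^c|$. By (2.1) and (H2),
$$\sigma^c_{ii}\le Ce^{2\Gamma_i(\tau)}\Big(1+\int_{\ell_0}^\tau e^{-2\Gamma_i(s)}\frac{ds}{a(s)}\Big).$$
If $e_i$ is compressed on side $k-1$, this gives
$$
\frac{\sigma_{ii}^c}a\le
\begin{cases}
e^{\delta\tau-(4-\delta)s_k+o(\tau)},& s_k\le\tau\le s_{k+2},\\
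e^{-s_{k-1}/(2Q^2)-(6-\delta)(\tau-s_{k-1})}+Ca^{-2},& s_{k-1}\le\tau\le s_k.
\end{cases}\tag{3.2}
$$
In particular the background stress is much weaker than the strain:
$$m\le Cae^{-\tau/(2Q^2)},\qquad \int_0^Tm\,dt=o(1).\tag{3.3}$$

### Stage zero

Take $u_0=0$ and $S_0=I$. Let $\phi(0)$ be the time-one flow of $-\frac13\operatorname{curl}(\chi(|x|)\,x\times\Gamma(\ell_0)x)$. Here $0\le\chi\le1$ is a fixed cutoff in the unit ball, equal to 1 near 0, with $|r\chi'|+|r^2\chi''|\le Q^{-3}$.

The gradient of this field is $\chi\Gamma(\ell_0)+O(Q^{-3}\ell_0)$, and $\max_i\Gamma_i(\ell_0)=\ell_0(1-3/(Q^2+Q+1))$. Hence
$$|\sigma_0|\le a_*:=a(\ell_0)e^{-\ell_0/Q^2}.$$
By Duhamel's formula, each dyadic block of $\nabla u$ and of $p$, and also $t^{-1/2}u$, is bounded by $C\sup\|\sigma-I-u\otimes u\|_\infty$. By Lemma 1 only $O(\ell_0)$ blocks matter. A continuity argument gives a solution up to $T=10/a(\ell_0)$ with $|\sigma|\le2a_*$ and $|\nabla u|+|p|\le C\ell_0a_*$.

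This solution satisfies (H1), (H3) and (3.3). In place of (H2) it has $|\dot A|\le\omega a(\ell_0)$.

### Notation for one step

Fix a *parent* stage of level $\ell=\ell_j$, and let $\ell'=\ell_{j+1}$. Define $n$ by $s_{n+1}\le\ell<s_{n+2}$. Relabel the axes cyclically so that the directions are:

| side | $n-2$ | $n-1$ | $n$ | $n+1$ |
|---|---|---|---|---|
| $\Gamma'$ | $(1,1,-2)$ | $(1,-2,1)$ | $(-2,1,1)$ | $(1,1,-2)$ |

Then, including on the bend at $s_{n+1}$,
$$\Gamma_2'=\max_i\Gamma_i'\ge1\quad\text{on }[2s_n,s_{n+2}].\tag{3.4}$$

## 4. A two-scale model

Let $\mathcal Tf=\nabla v$, where $-\Delta v+\nabla\pi=\operatorname{div}f$ and $\operatorname{div}v=0$. This is a Calderón–Zygmund operator with an even kernel $\mathcal K$.

### The shape of the patches

For an orthonormal frame $(\mathsf t,\mathsf n)$ write $U=U^\parallel\mathsf t+U^\perp\mathsf n$. Let $0\le\psi\le1$ be smooth, equal to 0 on $(-\infty,c]$ and to 1 on $[2c,\infty)$. Define
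$$V_{\mathsf t}(U)=\int_0^{U^\parallel-c(U^\perp)^2/2}e^{-2\mathsf t_2y}\psi(y)\,dy,$$
multiplied by a cutoff equal to 1 for $|U|\le25$ and supported in $|U|\le30$. Put $G_{\mathsf t}=e^{2U_2}\nabla V_{\mathsf t}$. For $|U|\le25$ and $|U^\perp|\le3c$,
$$G_{\mathsf t}(U)=\psi\big(U^\parallel-c(U^\perp)^2/2\big)\,(1+O(c))\,(\mathsf t-cU^\perp\mathsf n).\tag{4.1}$$
This field switches on near $U^\parallel=0$, pushes along $\mathsf t$, and corrects transverse drift.

For $\zeta\in\mathfrak h$, let $\mathcal K_0(\zeta)$ be the diagonal part of $\mathcal K(x)[e_2\otimes e_2]$ at $x_i=e^{\zeta_i}$.

**Lemma 4.** *There is $g(\mathsf t,\zeta)\ge0$, with a smooth compactly supported square root, such that for all unit $\mathsf t$ and all $U\in\mathfrak h$,*
$$\Big|8\sqrt3\int_{\mathfrak h}\mathcal K_0(U+\zeta)g(\mathsf t,\zeta)\,d\zeta-\nabla V_{\mathsf t}(U)\Big|\le\omega e^{\delta|U|/4}.$$
*Here $d\zeta$ is Euclidean area.*

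*Proof.* Differentiating the Stokeslet shows that a point stress $e_2\otimes e_2$ generates the velocity $xH(x)$, where $8\pi H=|x|^{-3}-3x_2^2|x|^{-5}$. With $\mathcal V=x_1x_2x_3H$ we have
$$x_1x_2x_3\,\partial_i(x_iH)=x_i\partial_i\mathcal V\qquad\text{(no sum)}.$$
The function $\mathcal V$ is homogeneous of degree zero. So $\mathcal K_0$ is a constant multiple of the gradient of a nonzero, exponentially decaying function on $\mathfrak h$.

Consider the Banach space of continuous fields that are $o(e^{\delta|U|/4})$ at infinity. Suppose $\nabla V_{\mathsf t}$ is not in the closed cone generated by the integrals in the statement. By Hahn–Banach there is a finite vector measure $\mu$ with
$$\int\nabla V_{\mathsf t}\cdot d\mu<0,\qquad \int\nabla\mathcal V(U+\zeta)\cdot d\mu(U)\ge0\quad\text{for all }\zeta.$$
The last function of $\zeta$ has integral zero, so it vanishes. Since $\widehat{\mathcal V}$ is analytic and not identically zero, $\operatorname{div}\mu=0$. This contradicts the first inequality.

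A partition of unity in $\mathsf t$ makes the approximation uniform. Finally, approximate $\sqrt g$ by a smooth function. ∎

Choose a weight $0\le\rho\le a'$ supported in $(\ell,\ell')$, equal to $a'$ on $[\ell+h,\ell'-h]$, with $\sqrt\rho$ smooth on scale $h$. If $j=0$, add a bump of mass $a(\ell)$, with a smooth square root, supported in $(\ell-2,\ell-1)$. This bump starts the motion.

On the positive octant define $s=s(X)$ and $\zeta\in\mathfrak h$, and then the envelope $R$, by
$$\log X=-\frac sh(1,1,1)-\Gamma(s)+\zeta,\qquad R(X)=h\rho(s)e^{-2\Gamma_2(s)}g(\mathsf t(s),\zeta).\tag{4.2}$$
Extend all objects to the other octants by reflection. Put
$$P_*=a(\ell)e^{-2\Gamma_2(\ell)},\qquad P(t)=P_*e^{2A_2(t)}.$$
By (3.4), $R$ and its derivatives in $\log X$ are $O(hP_*)$. On the support of $R$, $e^{-C\ell}\le|X_i|\le1$.

### The equations

The model depends on a label $X$ and a phase $\theta\in\mathbb R/2\pi\mathbb Z$. Brackets denote the mean in $\theta$, and dots denote time derivatives at fixed $X$.

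A mean flow $\varphi$, with $\varphi(0)=D(0)X$, has velocity $v$, and
$$
\begin{gathered}
\nabla v=\dot A+E,\qquad E=\mathcal T(\langle\Sigma\rangle-\Sigma_\infty),\\
\dot F=(\dot A+E_1)F,\qquad E_1=E+w\otimes\nu,\qquad w=-(I-\nu\otimes\nu)(\Sigma-\langle\Sigma\rangle)\nu,\\
\Sigma=\Sigma'+rB\otimes B,\qquad B=\mathfrak d^{1/2}Fe_1,\qquad \dot{\mathfrak d}=-(\lambda+\Lambda)\mathfrak d,\quad \mathfrak d(0)=1 .
\end{gathered}\tag{4.3}
$$
The remaining notation is as follows.

- $\mathcal T$ acts in the variable $x=\varphi(t,X)$.
- $\nu=\xi/|\xi|$, where $\xi=\nabla\varphi^{-T}\mathbf k$ and $\mathbf k$ is constant in each octant.
- $\Sigma'=FSF^T$, with $S$ given by (2.1) and $S_0=I$.
- $\Lambda=2|F^{-T}e_2|^{-2}$ if $\lambda=0$, and $\Lambda=0$ if $\lambda>0$.
- The subscript $\infty$ denotes values at infinity, where $F=D$ and $\Sigma'=\sigma^c$.

If $n\ge N$, the data are
$$F(0)=D(0),\quad \mathbf k=(1,\vartheta_0,0),\quad \vartheta_0=e^{(\Gamma_2-\Gamma_1)(s_n)},\quad r=\epsilon+\hat r,\quad \hat r=\epsilon\sqrt{2R/P_*}\cos\theta.$$
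The small number $\epsilon$ is fixed in (5.4).

In the finitely many steps with $n=N-1$ we insert the patches directly:
$$\epsilon=r=0,\qquad \mathbf k=e_1,\qquad F(0)=D(0)(I+\sqrt{2R}\cos\theta\,e_2\otimes e_1).$$

In both cases $w\perp\xi$ and $\langle w\rangle=0$, so
$$F=\nabla\varphi\,(I+b\otimes\mathbf k),\qquad b\perp\mathbf k,\qquad\langle b\rangle=0.\tag{4.4}$$
Off the support of $R$ nothing depends on $\theta$, and $b=w=0$.

For $x\ne0$ let $B_x=B(x,|x|/4)$ and
$$\|f\|_x=\sup_{B_x}|f|+|x|^\beta[f]_{C^\beta(B_x)}.$$

**Lemma 5.** *The model has a smooth solution as long as $\dot\tau\asymp a$, $\tau\le2\ell$ and $|\nabla v|+|\Sigma|\le C_*a$, where $C_*$ is independent of $\beta$ and $h$. The differences of $F,\Sigma,B,\mathfrak d,\nabla v$ from their values at infinity are $O(e^{C\ell}\langle X\rangle^{-1})$, with any fixed number of derivatives in $X$ and $\theta$. For $f=\langle\Sigma\rangle-\Sigma_\infty$,*
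$$\|(\mathcal Tf,\mathcal Pf)\|_\infty\le C\ell\|f\|_\infty+e^{-100\ell},\qquad |x|^{1/2}[\mathcal Tf]_{C^{1/2}(B_x)}\le e^{C_1\ell},\tag{4.5}$$
*where $C_1$ is independent of $\beta$ and $h$.*

*Proof.* The values of $\nu$ off the support of $R$ are irrelevant, so we may extend its initial value smoothly, equal to $e_1$ outside a neighbourhood of that support. Let $\nu'$ be the direction of $F^{-T}e_2$. If $\lambda=0$, then $\Lambda=2\nu'\cdot\Sigma'\nu'$.

The unknowns $\Sigma'/a$, $B/\sqrt a$, $r$, $\nu$, $\nu'$ are bounded. Their material derivatives are polynomials in these unknowns and in $\theta$-means of such polynomials, multiplied by $\nabla v$ or by $O(a)$ functions of time.

The operator $\mathcal T$ is bounded on $L^2(\langle x\rangle^2dx)$ and on $L^6(|x|^3dx)$, because these are Muckenhoupt weights. Transport and Moser estimates therefore give local existence. They also bound by $Ca$ the growth rate of the weighted $H^k$ norms and of $\||x|^{1/2}\nabla\cdot\|_{L^6}$, uniformly in $\theta$. Moreover $\int a\,dt\le C\ell$.

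Initially all these norms are at most $e^{C\ell}$. The last norm is scale invariant, and the data occupy $O(\ell/h)$ dyadic shells. So for large $N$ its exponent does not depend on $h$.

Sobolev's inequality, Morrey's inequality and a dyadic decomposition now give the claims. Derivatives in $\theta$ are estimated by differentiating the equations. ∎

## 5. Creating the patches

Let $t_2$ be the time at which the parent's clock equals $\max(0.99\ell,\ell_0)$.

**Proposition 6.** *With $Y=D(t_2)^{-1}\varphi(t_2,X)$,*
$$\Sigma(t_2)=2\cos^2\theta\,R(Y)e^{2A_2}e_2\otimes e_2+O(e^{-\kappa\ell}P).\tag{5.1}$$
*For $t<t_2$, the quantities $\Sigma-\sigma^c$, $E_1$ and $\mathcal P(\langle\Sigma\rangle-\Sigma_\infty)$ are $O(e^{-\kappa\ell}a)$. Also $\epsilon\le e^{-\kappa\ell}$.*

*Proof.* First suppose $n\ge N$. Let $t_0$ and $t_1$ be the times with clocks $\max(3s_n/7,\ell_0)$ and $2s_n$.

Write $f\preceq g$, or $f=O_*(g)$, if $|f|\le e^{Cs_{n-2}}g$ with an *absolute* constant $C$. Such factors absorb $e^{o(\ell)}$. For large $Q$ they are beaten by
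$$\varsigma=e^{-s_{n-1}/4}.$$

Let $\tilde\tau=\tau+o(\ell)$ be $\tau$ plus the total length of the bends traversed. Increments of each $A_i$ lie between $-2\Delta\tilde\tau-C$ and $\Delta\tilde\tau+C$. We use exponentials of $\tilde\tau$ as weights in Gronwall's inequality. On $[0,t_1]$ we have $e^{2\tilde\tau}\preceq a$.

Put $\vartheta=\vartheta_0e^{A_1-A_2}$, and let $\bar\nu$ be the direction of $D^{-1}\mathbf k=e^{-A_1}(1,\vartheta,0)$. The table of directions and (3.2) give
$$e^{\tau}\preceq e^{A_1},\qquad \vartheta\le C,\qquad \vartheta\preceq e^{3s_{n-1}+3(\tau-s_n)}\qquad(\tau\le s_n),\tag{5.2}$$
$$\vartheta\asymp e^{-3|\tau-s_n|},\qquad \sigma^c_{22}\preceq e^{-12s_n/7}a,\qquad \sigma^c_{33}\preceq e^{-4s_{n-1}}a\qquad(t_0\le t\le t_1).\tag{5.3}$$

**Step 1: the linear response.** Write $\mathcal A\Theta=\dot A\Theta+\Theta\dot A-\lambda\Theta$. On $[t_0,t_1]$ solve
$$\dot\Theta^L=\mathcal A\Theta^L+\sigma^c_{11}(We_1\otimes e_1+e_1\otimes We_1),\qquad W=-\big((I-\bar\nu\otimes\bar\nu)\Theta^L\bar\nu\big)\otimes\bar\nu,$$
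with $\Theta^L(t_0)=B_\infty\otimes B_\infty$. This problem does not involve $\epsilon$. Only the entries $11$, $12$, $21$ of $\Theta^L$ are nonzero, and the third row and column of $W$ vanish. Define
$$\mathcal J=2\int_{t_0}^{t_1}e^{2(A_2(t_1)-A_2(t))-\lambda(t_1-t)}\,W_{21}\Theta^L_{12}\,dt .$$
We claim that $\mathcal J>0$ and $a(2s_n)\preceq\mathcal J\preceq a(2s_n)$.

Let $b_*$ and $\mu_*=o(1)$ be the values of $e^{2A_1}$ and $\sigma^c_{11}/a$ at $\tau=s_n$. By (2.1), the function $\mathsf s=e^{\lambda t-2A_1}\sigma^c_{11}$ is nondecreasing and varies by $o(1)$ on $[t_0,t_1]$. Also $1\le\mathsf s\preceq1$.

The solution $\Theta^0$ of $\dot\Theta^0=\mathcal A\Theta^0$ with the same data is comparable to $e^{2A_1}e_1\otimes e_1$. The corresponding $W^0$ satisfies $|W^0|\le Cb_*\vartheta$ and
$$W^0_{21}=\Theta^0_{11}\bar\nu_1^3\bar\nu_2\ge0,\qquad W^0_{21}\asymp b_*\ \text{ for }s_n\le\tau\le s_n+1.$$
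Gronwall's inequality with weight $e^{2(\tau\wedge s_n)}$ gives $|\Theta^L-\Theta^0|+|W-W^0|\le C\mu_*b_*$.

The function $y=e^{\lambda t-A_1-A_2}\Theta^L_{12}$ satisfies $\dot y=\mathsf s\,\vartheta W_{21}/\vartheta_0$. Since $\int\vartheta\,dt\asymp1/a(s_n)$, we get $y(t_1)\asymp\mathsf s\,b_*/(\vartheta_0a(s_n))$ and $|y|\le Cy(t_1)$. Finally,
$$\mathcal J=e^{2A_2(t_1)-\lambda t_1}\int_{t_0}^{t_1}\mathsf s^{-1}\,\frac{d(y^2)}{dt}\,dt .$$
Integrating by parts and using the monotonicity of $\mathsf s$ proves the claim.

Now set
$$\epsilon^2=P(t_1)/\mathcal J.\tag{5.4}$$
Then $e^{-\delta\ell}\preceq\epsilon^2\preceq e^{-\delta\ell}$, so $e^{-13s_n/8}\preceq\epsilon\preceq e^{-13s_{n-1}/8}$. With $\eta=\epsilon+\epsilon^2e^{3s_{n-1}}$ and $Q$ large, it follows that
$$\eta\preceq\varsigma,\qquad \eta\,e^{-4s_{n-1}}\preceq\epsilon\varsigma,\qquad e^{3s_{n-1}-12s_n/7}\preceq\epsilon\varsigma.\tag{5.5}$$

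**Step 2: size of the perturbation.** The difference $\Theta=\Sigma-\Sigma_\infty$ satisfies
$$\dot\Theta=\mathcal A\Theta+E_1\Sigma+\Sigma E_1^T-\mathcal D,\qquad \mathcal D=\Lambda rB\otimes B-(\Lambda rB\otimes B)_\infty.\tag{5.6}$$
We have $|\mathcal D|\le C\epsilon\|\Sigma\|_\infty^2$. By (4.5), $|E_1|\le C\ell\|\Theta\|_\infty+e^{-100\ell}$. The term $e^{-100\ell}$ is negligible in every estimate below.

While $|\Theta|\le\sqrt\epsilon\,a$, (3.3) gives $C\ell\int\|\Sigma\|_\infty dt=o(\ell)$. Gronwall's inequality and continuity therefore give, on $[0,t_1]$,
$$\Theta,\;E_1=O_*(\epsilon a),\qquad F-D=O_*(\epsilon e^\tau).\tag{5.7}$$

**Step 3: the direction of the layers.** For $\tau\le s_n$ put $Z=FD^{-1}-I$. Let $d(t)$ and $d_0(t)$ be the suprema of $|Z|$ and $|\langle Z\rangle|$ up to time $t$. By (4.4), (5.2) and (5.7),
$$d\le d_0+O_*(\epsilon).$$
While $d\le\frac12$ we have $\nu=\bar\nu+O(d_0)$ on the support of $R$. Expanding (2.1) and the formula for $B$ gives
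$$\Sigma=\sigma^c+rB_\infty\otimes B_\infty+\mathcal LZ+O\big(m(d^2+\epsilon d)\big).$$
Here $\mathcal L$ is linear in the history of $Z$, its coefficients do not depend on $X$ or $\theta$, and $|\mathcal LZ|\le Cmd$. Since $B_\infty\parallel e_1$ and $\langle r\rangle=\epsilon$,
$$|E_1|\le C\ell md+Cm\epsilon\vartheta,\qquad |E|\le C\ell md_0+O_*(m\epsilon d).$$
The equations for $Z$ and its mean are
$$\dot Z=[\dot A,Z]+E_1(I+Z),\qquad \langle\dot Z\rangle=[\dot A,\langle Z\rangle]+E(I+\langle Z\rangle).$$
Apply Gronwall's inequality with weight $e^{3\tilde\tau}$ to the first equation and then to the second. By (5.2),
$$d\preceq\epsilon\,e^{3s_{n-1}+3(\tau-s_n)},\qquad d_0\preceq\epsilon^2e^{3s_{n-1}+3(\tau-s_n)}.\tag{5.8}$$
Thus $d\le d_0+O_*(\epsilon)\preceq\varsigma$, and $d\le\frac12$ persists.

On side $n$, the covector $D^{-1}\mathbf k$ grows at the largest possible rate. So the relative error in $\xi$ increases only by a bounded factor and by $C\int\|E\|_\infty\preceq\epsilon$. Hence
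$$\nu-\bar\nu=O_*(\eta)\quad\text{on }[0,t_1].\tag{5.9}$$

**Step 4: the quadratic response.** By (5.5) and (5.8), $\Theta=\hat r\Theta^L+O_*(\epsilon^2\varsigma a)$ at $t_0$. This is exact if $t_0=0$.

Also $\Lambda(t_0)\le C\sigma^c_{22}(t_0)$, and $\Lambda$ grows at most like $e^{2\tilde\tau}$. So $\mathcal D=O_*(\epsilon^2\varsigma a^2)$ on $[t_0,t_1]$.

Subtract the equation of $\hat r\Theta^L$ from (5.6). Using $\langle\hat r\rangle=0$, (5.3) and (5.9), Gronwall's inequality gives
$$\Theta=\hat r\Theta^L+O_*(\epsilon\eta a),\qquad E_1=\hat rW+O_*(\epsilon\eta a).$$
By (5.3) and (5.5), it follows that
$$E_1\Sigma e_2=\hat r^2\,\Theta^L_{12}\,We_1+O_*(\epsilon^2\varsigma a^2),\qquad E_1\Sigma e_3=O_*(\epsilon^2\varsigma a^2).$$
Integrating (5.6) entry by entry yields
$$\Theta_{23},\Theta_{33}=O_*(\epsilon^2\varsigma a),\qquad \Theta_{22}=O_*(\epsilon^2a),\qquad \Theta_{22}(t_1)=\hat r^2\mathcal J+O_*(\epsilon^2\varsigma a).$$

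It remains to estimate the first column. On side $n$, the propagator of $\mathcal A$ on this column is $O(e^{-\Delta\tau})$. The source is at most
$$C\ell\|\Sigma\|_\infty\big(\|\Theta e_1\|_\infty+O_*(\epsilon^2a)\big)+|\mathcal D|.$$
For $\tau\ge\frac32s_n$ we have $\Sigma=O_*(\varsigma a)$, by (3.2), (5.3) and (5.7). Hence
$$\Theta(t_1)e_1=O_*\big((\epsilon e^{-3s_n}+\epsilon^2\varsigma)a\big)=O_*(\epsilon^2\varsigma a).$$
By (5.4), we have shown that at $t=t_1$,
$$\Theta=2\cos^2\theta\,R(X)e^{2A_2}e_2\otimes e_2+O(e^{-2\kappa\ell}P).\tag{5.10}$$

**Step 5: passive stretching.** On $[t_1,t_2]$, (3.4) bounds the propagator of $\mathcal A$ by $CP(t)/P(t')$. It also preserves the bound $\epsilon\Lambda\le CP$, which holds at $t_1$. While $|\Theta|\le P$, the sources in (5.6) are therefore $O(\ell P(m+P))$.

Now $P/a\asymp e^{-\delta(\ell-\tau)}$. Together with (3.3), this gives
$$\ell\int_{t_1}^{t_2}(m+P)\,dt+\frac{m(t_2)}{P(t_2)}\le e^{-2\kappa\ell}.$$
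So (5.10) persists up to $t_2$.

By symmetry $v_i=0$ on $\{x_i=0\}$, so $v_i/x_i=\dot A_i+O(\|E\|_\infty)$. Thus $\log Y=\log X+O(e^{-2\kappa\ell})$, and (5.1) follows. The other assertions follow from (4.5), (5.7) and (5.10).

Finally suppose $n=N-1$. Then $A_1(0)<0$ and $P(0)\ge e^{\ell_0}$, so (5.10) holds at $t=0$. We apply Step 5 from that time. ∎

## 6. The cascade

For $t\ge t_2$ we use the labels $Y$, and we write $x(t,Y)$ for the mean flow. Put
$$\sigma^m=R(Y)\,\partial_{Y_2}x\otimes\partial_{Y_2}x,\qquad \sigma^e=\langle\Sigma\rangle-\Sigma_\infty-\sigma^m .$$
The strain felt by the patch with index $s$ is defined by
$$A(s,t_2)=A(t_2),\qquad \partial_tA(s,t)=\dot A(t)+\int_{\{s(Y)<s\}}\mathcal K(x)\sigma^m\,dx .$$
By symmetry it lies in $\mathfrak h$. From now on $\tau$, $z$ and $\mathfrak e$ refer to $A(\infty,t)$, with the defect taken at level $\ell'$. Put $U(s,t)=A(s,t)-\Gamma(s)$.

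We shall show that
$$\big|\partial_s\partial_tA-\rho(s)G_{\mathsf t(s)}(U)\big|\le2\omega\rho(s)e^{2U_2+\delta|U|/4}.\tag{6.1}$$
First we derive its consequences. Constants in this section do not depend on $h$.

**Lemma 7.** *As long as (6.1) holds and $\tau\le\ell'+4$, we have $t<T$ and*
$$
\begin{gathered}
A(s,t)=\Gamma(\tau\wedge(s\vee\ell))+O(1),\qquad |\partial_tA(s,t)|\le Ca(\tau\wedge(s\vee\ell)),\\
|\partial_s\partial_tA|\le Ca(\tau)e^{-\delta|s-\tau|/2},\qquad a(s)e^{2U_2}\le Ca(\tau)e^{-\delta|s-\tau|}\ \text{ on }\operatorname{supp}\rho .
\end{gathered}\tag{6.2}
$$
*For $\tau\le\ell-\sqrt\ell+1$, the defect exceeds that of the parent by at most $e^{-\delta\sqrt\ell/4}$. Afterwards $\mathfrak e\le C\sqrt c$, and $\mathfrak e\le Cc$ for $\tau\ge(\ell+\ell')/2$. The last two constants are absolute.*

*Proof.* Assume first that $j\ge1$. We use a continuity argument with the following assumptions.

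- $\mathfrak e\le2$.
- $|A(s,t)-A(\infty,t)|\le c^3$ for $s\ge\tau$.
- For $\ell\le s\le\tau\wedge\ell'$, in the frame at $s$, we have $\partial_tU^\parallel\in[\frac12,2]\,a(s)$ and $|\partial_tU^\perp|\le c^2a(s)$.

*Patches with $s\ge\tau$.* Here $U=\Gamma(\tau)-\Gamma(s)+z\mathsf n(\tau)+O(c^3)$, so $U_2\le-(s-\tau)+1$ by (3.4). If $s-\tau\ge100$, then $|U|>30$. Otherwise the small curvature gives $U^\parallel<c$. In both cases $G_{\mathsf t}(U)=0$.

By (6.1), these patches together contribute $O_Q(\omega a\,e^{-\delta(\ell-\tau)_+/2})$ to the strain rate. For any $s\ge\tau$, the contribution of the indices above $s$ has time integral $O_Q(\omega)$. This improves the second assumption and proves the claims about the defect for $\tau\le\ell$.

*Patches with $s\le\tau$.* The time elapsed since the clock passed $s$ is at most $1.1/a(s)+8/a(\ell')$. For $s=\ell$ this shows that the parent's clock stays below $\ell+2$, so $t<T$. In general it gives
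$$|U|\le25,\qquad |U^\perp|\le\sup|z|+Cc^2,\qquad U^\perp=z(t)+O\big(c^2(1+\tau-s)\big).$$
The factor $\psi$ in (4.1) equals 1 once $\tau-s\ge Cc$. By (H2), the parent contributes
$$a(\ell)\big[(1+O(\sqrt c))\,\mathsf t(\ell)+O(c^{5/2})\,\mathsf n(\ell)\big].\tag{6.3}$$

Integrate (6.1) in $s$, using (4.1). Frames at $s$ and $s'$ differ by $O(\omega|s-s'|)$, and $\omega,h\ll c^3$. With $\hat a=a(\tau\wedge\ell')$ and $\mu=a(\ell)/\hat a$, we obtain
$$\frac{\dot\tau}{\hat a}=1+O(c+\sqrt c\,\mu),\qquad \frac{\dot z}{\hat a}=-c(1-\mu)z+O(c^3+c^{5/2}\mu).$$
Since $|z|\le2c^{3/2}$ at $\tau=\ell$, it follows that
$$|z|\le Cc^{3/2}e^{-c(\tau-\ell)/2}+Cc^2,\qquad \mathfrak e\le C\sqrt c\,e^{-c(\tau-\ell)/2}+Cc .$$
The same integration, stopped at $s$, gives $\partial_tU^\parallel=(1+O(\sqrt c))a(s)$ and $\partial_tU^\perp=O(c^{5/2})a(s)$. All the assumptions are improved, and (6.2) follows from them.

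If $j=0$, the patches in the extra bump start with $U^\parallel\in[1,2]$ and $U^\perp=0$. The total time is at most $2/a(\ell)$. By (4.1) and (6.1) they keep $U^\parallel\in[\frac12,5]$ and $U^\perp=O(\omega)$. They therefore supply the strain (6.3) in place of the parent, and the rest of the argument is unchanged. ∎

**Proposition 8.** *The model exists until $\tau=\ell'+4$, and (6.1) holds throughout. Moreover $\Sigma$, $\nabla v$, $w$ and $\mathcal P(\langle\Sigma\rangle-\Sigma_\infty)$ are $O(a)$, and*
$$\nabla v(t,0)=\partial_tA(\infty,t)+O(e^{-\kappa\ell/10}a).$$

*Proof.* Put $s_x=-h\log|x|$. We assume (6.1), the bounds $|\nabla v|+|\Sigma|\le C_*a$, and
$$\|\sigma^m\|_x\le h^{3/4}a\,e^{-\delta|s_x-\tau|/2},\tag{6.4}$$
$$|s_x-s(Y)|\le h^{7/8}(1+|s(Y)-\tau|)\quad\text{on }\operatorname{supp}\sigma^m,\tag{6.5}$$
$$|\sigma^e|+|w|\le e^{-\kappa\ell/8}a.\tag{6.6}$$
We improve each of these. At $t_2$ we have $x=DY$, and the same computations, with (5.1), show that they hold initially.

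**Step 1: the velocity.** The field $\sigma^m$ is transported and stretched by $v$, so it can be added to the unknowns in Lemma 5. Thus (4.5) holds for $\sigma^e$. Interpolating with (6.6), and taking $\beta$ small compared with $\kappa/C_1$, we get
$$\|\mathcal T\sigma^e\|_x\le e^{-\kappa\ell/10}a.$$

For $\mathcal T\sigma^m$, split the integral into three regions.

- On $|y|\asymp|x|$ use the Schauder estimate.
- On $|y|\ll|x|$ the kernel is $O(|x|^{-3})$.
- On $|y|\gg|x|$ we have $\mathcal K(x-y)-\mathcal K(y)=O(|x||y|^{-4})$.

The weight in (6.4) varies no faster than $|x|^{\pm h}$. So on $B_x$, the function $\mathcal T\sigma^m$ differs from the constant $\int_{|y|>|x|}\mathcal K\sigma^m$ by at most $C_\beta$ times that weight, in the norm $\|\cdot\|_x$.

By (6.5), replacing $\{|y|>|x|\}$ by $\{s(Y)<s_x\}$ affects $O(h^{-1/8}(1+|s_x-\tau|))$ dyadic shells. Therefore
$$\|\nabla v-\partial_tA(s_x,t)\|_x\le C\,\Omega(s_x,t),\qquad \Omega(s,t)=a\big(h^{1/2}e^{-\delta|s-\tau|/4}+e^{-\kappa\ell/10}\big).\tag{6.7}$$
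With (6.2), this improves the bound on $\nabla v$ for a suitable fixed $C_*$.

Estimate (6.7) also holds for $v_i/x_i-\partial_tA_i(s_x,t)$. Indeed, $v_i/x_i$ is the average of $\partial_iv_i$ over the points obtained from $x$ by multiplying $x_i$ by $y\in(0,1)$. These points have modulus between $y|x|$ and $|x|$, which costs at most the integrable factor $Cy^{-1/2}$.

**Step 2: trajectories.** Along any trajectory $|\dot s_x|\le Ch\dot\tau$, so $\int\Omega\,dt\le Ch^{1/2}$. Let $s^*$ be the value of $s_x$ at the time when $|s_x-\tau|$ is least. Then $|s_x-s^*|\le Ch|s_x-\tau|$, and (6.2) gives
$$\nabla v=\partial_tA(s^*,t)+O(\Omega).$$
By (3.4), (6.2) and Duhamel's formula, the propagator of $\nabla v$ from $t'$ to $t$ has norm at most
$$Ce^{A_2(s^*,t)-A_2(s^*,t')}\le Ce^{\Gamma_2(\tau(t))-\Gamma_2(\tau(t'))}.\tag{6.8}$$
On the support of $\sigma^m$, (6.5) allows us to take $s^*=s=s(Y)$. Hence
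$$\log x=-\frac sh(1,1,1)+U+\zeta+O(h^{1/2}),\qquad \partial_{Y_2}x=e^{A_2(s,t)}\big(e_2+O(h^{1/2})\big).\tag{6.9}$$
This improves (6.5). By (4.2) and (6.2), it also gives
$$|\sigma^m|\le Ch\,a\,e^{-\delta|s-\tau|}.\tag{6.10}$$

We have $dx=dY=\sqrt3\,h^{-1}Y_1Y_2Y_3\,ds\,d\zeta$. The function $x_1x_2x_3\mathcal K(x)$ is bounded and Lipschitz in $\log x$. Summing over the eight octants and using (6.9),
$$\partial_s\partial_tA=\rho(s)e^{2U_2}\Big(8\sqrt3\int\mathcal K_0(U+\zeta)\,g(\mathsf t(s),\zeta)\,d\zeta+O(h^{1/2})\Big).$$
Lemma 4 now improves (6.1).

**Step 3: the Hölder bound.** Let $x$ lie in the support of $\sigma^m(t)$, with index $s$, and let $|x'-x|=d|x|$. By (6.10) we may assume that $d$ is small. Follow both points backward to a time $t'$ with clock $\tau'$.

By (6.2) and (6.7), their relative distance is at most $Cd\,e^{C(s-\tau')_+}$, as long as this quantity is below $\frac14$. During that period we use the Hölder part of (6.7). At earlier times both points have indices $s+O(h(1+|s-\tau'|))$, and we use the supremum part.

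In either case the values of $\nabla v$, and of $v_i/x_i$, at the two points differ by at most
$$Cd^\beta e^{C\beta(s-\tau')_+}a(\tau')\big(h^{1/2}e^{-\delta|s-\tau'|/5}+e^{-\kappa\ell/10}\big).$$
The constant in the exponent does not depend on $\beta$. For small $\beta$ the time integral is therefore $O(h^{1/2}d^\beta)$. By (6.8), the vectors $e^{-A_2(s,t)}\partial_{Y_2}x$ at the two points differ by $O(h^{1/2}d^\beta)$. So do the vectors $\log x-\log Y$.

Also $|\log x-\log x'|\le Cd\,e^{C(s-\tau)_+}$ whenever the right side is at most 1. In that case we use the Lipschitz bound for $R$ in $\log Y$, and otherwise we use (6.10). We obtain
$$|\sigma^m(x)-\sigma^m(x')|\le Ch\,a\,e^{-(\delta-C\beta)|s-\tau|}d^\beta .$$
This improves (6.4).

**Step 4: the microstructure.** Let $\hat P=P_*e^{2\Gamma_2(\tau)}$. Because $\ell'-\ell=\gamma\ell$, we have $\hat P\le Ce^{\delta\gamma\ell}a\le e^{\kappa\ell/100}a$.

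By (6.6), $\int|w|\,dt\le1$, so (6.8) also holds for the propagator of $\nabla v+w\otimes\nu$. Now
$$\dot\Sigma=(\nabla v+w\otimes\nu)\Sigma+\Sigma(\nabla v+w\otimes\nu)^T+\lambda(I-\Sigma)-\Lambda rB\otimes B,$$
and the last term is nonpositive. Hence (5.1) gives
$$|\Sigma|\le C\hat P,\qquad |\Sigma|_{\theta=\pi/2}\le Ce^{-\kappa\ell}\hat P.$$

Since $w\perp\xi$, we have $\frac d{dt}(\xi\cdot\Sigma'\xi)=\lambda(|\xi|^2-\xi\cdot\Sigma'\xi)$, with initial value $|\mathbf k|^2$. So $\nu\cdot\Sigma'\nu$ does not depend on $\theta$. Evaluating at $\theta=\pi/2$ shows that it is $O(e^{-\kappa\ell}\hat P)$.

Cauchy–Schwarz for the form $\Sigma'$, together with $rB\otimes B\le2\epsilon\Sigma'$, now gives
$$|w|\le2\sup_\theta|\Sigma\nu|\le Ce^{-\kappa\ell/2}\hat P.$$
Moreover $\Lambda r|B|^2\le C\epsilon\hat P^2$. Duhamel's formula with the propagator of $\nabla v$ then yields
$$\Sigma=2\cos^2\theta\,\sigma^m+O(e^{-\kappa\ell/4}a).$$
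Since $|\Sigma_\infty|\le2m$, this improves (6.6) and the bound on $\Sigma$.

The continuity argument is closed. The pressure is estimated by the splitting of Step 1, because (6.10) gives $\int|y|^{-3}|\sigma^m|\,dy\le Ca$. Finally, $\nabla v(t,0)-\partial_tA(\infty,t)=\mathcal T\sigma^e(0)$. ∎

## 7. From the model to an exact solution

We now prove Proposition 3. In this section $O(\cdot)$ may hide a factor $e^{C\ell}$, with $C$ independent of $L$ and of the parameter $K$ below.

Put $L_*=L^{J/(J-3)}$. Lemma 1 and interpolation with (H3) give
$$\nabla^i(\nabla u,p,\sigma,F\circ\phi^{-1})=O(L_*^i)\quad(i\le2)$$
for the parent. In particular $\nabla\partial_t^2\phi$ and $\ddot A$ are $O(L_*^2)$. Take $K\ge e^{C\ell}$ and $\varrho=K^{-10}L_*^{-1}$. The model label $X$ will correspond to the physical label $\varrho X$.

### Three volume-preserving maps

The map $D^{-1}\varphi$ is the flow of $V=D^{-1}(v-\dot Ax)(D\,\cdot)$. By Lemma 5 and its proof, $V=O(1)$ and its derivatives are $O(\langle X\rangle^{-1})$. Cut $V$ off on $K^2\le|X|\le2K^2$, restore zero divergence with the Bogovskii operator on this annulus, and symmetrize. Let $\Xi_0$ be the resulting flow. It equals $D^{-1}\varphi$ for $|X|\le K^2/2$. Elsewhere $\nabla\Xi_0-I$ and $\partial_t\nabla\Xi_0$ are $O(K^{-1})$.

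Given a profile $f(X,\theta)\perp\mathbf k$ of mean zero and a frequency $\mu$, consider the field
$$-\operatorname{curl}\big(\mu^{-2}|\mathbf k|^{-2}\,\mathbf k\times\partial_\theta^{-2}f(X,\mu\mathbf k\cdot X)\big).\tag{7.1}$$
Its leading term is $\mu^{-1}\partial_\theta^{-1}f$. Suppose each $X$-derivative of $f$ costs at most $O(K^{-10}\mu)$. Along the flow of (7.1), the phase and the profile then change by $O(K^{-10})$. Since $(f\otimes\mathbf k)^2=0$, the time-one map has gradient $I+f\otimes\mathbf k+O(K^{-10})$. This expansion may be differentiated in the parameter $t$.

Let $\Xi_1$ be this map for $f=b$ from (4.4), with phase $\theta=K^{10}\mathbf k\cdot X$.

Let $\chi=\chi_0(X_1/K^2,X_2/K,X_3/K)$, where $\chi_0$ is a radial cutoff supported in $B(0,\frac14)$ and equal to 1 near 0. Let $\varpi=\varpi_0(K^{10}X_1)$, where $\varpi_0$ is smooth and odd, vanishes on $[-\frac12,\frac12]$ and equals 1 on $[1,\infty)$. The factor $\varpi$ preserves the reflection symmetry.

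- If $\lambda=0$, let $\Xi_2$ be the map given by (7.1) with covector $e_2$, phase $\theta'=K^{20}X_2$ and profile $b'=\chi\varpi\sqrt{2r\mathfrak d}\,\sin\theta'\,e_1$.
- If $\lambda>0$, let $\Xi_2=\mathrm{id}$ and $b'=0$, and add $\chi^2\varpi^2r\,e_1\otimes e_1$ to $S_0$.

### The approximate solution

Define
$$\bar\phi(t,\varrho X)=\phi\big(t,\varrho\,\Xi_0\circ\Xi_1\circ\Xi_2(X)\big),$$
and define $\bar\sigma$ by (2.1). This flow is exactly volume preserving and symmetric. It equals the parent for $|X|\ge2K^2$.

Put $\hat F=F(I+b'\otimes e_2)$, where $F$ is the model field. Let $\hat\Sigma=\hat F\hat F^T$ if $\lambda=0$, and $\hat\Sigma=\Sigma'+\chi^2\varpi^2rB\otimes B$ if $\lambda>0$. Set
$$\hat p=p(t,0)+\mathcal P(\langle\Sigma\rangle-\Sigma_\infty)\circ\varphi+\nu\cdot(\Sigma-\langle\Sigma\rangle)\nu+p_s,\qquad p_s=\chi^2(\varpi^2-1)\epsilon|B|^2 .$$
Define $\bar p\circ\bar\phi$ by adding $\hat p-p(t,0)$ to $p\circ\phi$, cut off between $|X|=K^3/2$ and $|X|=K^3$.

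Each map displaces points by much less than the scale on which the next factor varies. So for $|X|\le K^3$ the chain rule and (2.1) give
$$(\nabla\bar\phi,\;\partial_t\nabla\bar\phi,\;\bar\sigma\circ\bar\phi,\;\bar p\circ\bar\phi)=(\hat F,\;\partial_t\hat F,\;\hat\Sigma,\;\hat p)+O(K^{-1}).\tag{7.2}$$

### The residual

In Lagrangian form the momentum equation says that $\partial_t^2\phi$ is the divergence of the Piola stress $((\nabla u-pI+\sigma)\circ\phi)\nabla\phi^{-T}$. Put
$$\hat{\mathsf T}=\partial_t\hat F\hat F^{-1}-\hat pI+\hat\Sigma,\qquad \Pi=\hat{\mathsf T}\hat F^{-T}.$$
By (7.2), the new Piola stress differs from that of the parent by $\Pi-\Pi_\infty$ plus an error. This error is $O(K^{-1})$ for $|X|\le K^3$ and $O(|X|^{-1})$ outside, so it is $O(K^{-1/2})$ in $L^q$.

We show that $\operatorname{div}\Pi=O(K^{-1/2})$ in $\dot W^{-1,q}$, using two facts.

- **(a)** A function of size $\varepsilon$, supported in a set of volume $\mathsf v$, has $\dot W^{-1,q}$ norm at most $C\varepsilon\mathsf v^{1/3+1/q}$. This is Sobolev's inequality.
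- **(b)** Let a matrix profile $f=O(1)$ have mean zero, satisfy $f\mathbf k=0$, and vary as in (7.1) with $\mu\le K^{20}$. Then $\operatorname{div}[f(X,\mu\mathbf k\cdot X)]=\operatorname{div}O(K^{-10})+O(K^{-10})$, with the same support. Indeed, the fast derivative vanishes, and we integrate $\operatorname{div}_Xf$ by parts twice in the phase.

*The phase $\theta'$.* This occurs only for $\lambda=0$. With $\xi'=F^{-T}e_2$, the equation for $\mathfrak d$ gives
$$\partial_t\hat F\hat F^{-1}=\dot FF^{-1}-|\xi'|^{-2}Fb'\otimes\xi',\qquad \hat\Sigma\xi'=Fe_2+Fb'.$$
Hence $\Pi e_2=\hat{\mathsf T}\xi'$ does not depend on $\theta'$. By (a) and (b) we may replace $\Pi$ by its mean in $\theta'$. Since $\hat F^{-T}=F^{-T}-\xi'\otimes b'$, this mean is
$$\big(\dot FF^{-1}-\hat pI+\Sigma'+\chi^2\varpi^2rB\otimes B\big)F^{-T}.$$
For $\lambda>0$ this expression is $\Pi$ itself. Write it as $\Pi_1+\Pi_2+\Pi_3$, where
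$$
\begin{aligned}
\Pi_1&=\big(\dot FF^{-1}-(\hat p-p_s)I+\Sigma\big)F^{-T},\\
\Pi_2&=(\chi^2-1)\,\epsilon\,(B\otimes B)F^{-T},\\
\Pi_3&=\chi^2(\varpi^2-1)\,\epsilon\,(B\otimes B-|B|^2I)F^{-T}.
\end{aligned}
$$

*The term $\Pi_1$.* By the choice of $w$ and $\hat p$, the vector $\Pi_1\mathbf k$ does not depend on $\theta$. So we may again pass to the mean. By (4.4), this mean is the Piola transform of
$$\nabla v-\big(p(t,0)+\mathcal P(\langle\Sigma\rangle-\Sigma_\infty)\big)I+\langle\Sigma\rangle,$$
which is divergence free by (4.3).

*The term $\Pi_2$.* It is supported in $|X|\gtrsim K$. Up to $O(|X|^{-1})$, it is a function of time multiplied by $(\chi^2-1)e_1\otimes e_1$. The divergence of the latter involves only $\partial_1\chi$, so it is $O(K^{-2})$ on a set of volume $O(K^4)$. Apply (a).

*The term $\Pi_3$.* On $\{X_1=0\}$, symmetry makes $B$ and $F^{-T}e_1$ parallel to $e_1$. Hence $\Pi_3e_1=O(K^{-10})$, and $\operatorname{div}\Pi_3=O(1)$ on a set of volume $O(K^{-8})$. Apply (a).

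Returning to physical labels multiplies the $L^q$ norms of these stress errors by $\varrho^{3/q}\le1$. The inertial error $\partial_t^2(\bar\phi-\phi)$ is $O(\varrho K^3L_*^2)$ on a ball of radius $\varrho K^3$. By (a) it is $O(K^{-14})$ in $\dot W^{-1,q}$. Thus the Eulerian error is $\operatorname{div}\mathsf E$ with
$$\|\mathsf E\|_{L^\infty L^q}\le e^{C\ell}K^{-1/2}.\tag{7.3}$$

### Closing the induction

By (7.2) and Propositions 6 and 8, the approximate solution is controlled with
$$M'=M+C_2a(\tau),$$
where $C_2$ does not depend on $C_0$. Its velocity bound exceeds that of the parent by at most $e^{-\ell}$. We have $\int a\,dt\le C\ell$ and $\ell'=(1+\gamma)\ell$. So (H3) holds at level $\ell'$, with room to spare, once $C_0$ is large.

By (H1), the data are changed only in a region where $\phi(0)$ is linear and $S_0=I$. The changes have frequency $O(K^{30}L_*)$. Those of $\phi(0)$ and $S_0$ vanish for $|X_1|\le K^{-10}/2$. Hence (H1) and the Lipschitz hypothesis of Lemma 2 hold with
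$$L'=K^{31}L_*.$$

Choose $J$ with $3/(J-3)\le\gamma/4$, and let $K=e^{C_3\ell}L^{\gamma/200}$. Choose $q$, depending only on $\gamma$, so large that $(L')^{200/q}\le K^{1/4}$. Then take $C_3$ large. By (7.3), Lemma 2 gives an exact solution with $|\mathcal U'-\bar{\mathcal U}|\le e^{-\ell}$. It is symmetric by uniqueness.

The maps $\Xi_1$ and $\Xi_2$ are the identity near the origin, so $\nabla\bar u(t,0)=\nabla v(t,0)$. Propositions 6 and 8 and Lemma 7 therefore give (H2) at level $\ell'$, on stopping when the exact clock reaches $\ell'+3$. Indeed, for $\tau\le\ell-\sqrt\ell+1$ the increase in the defect is much smaller than $1/\ell-1/\ell'$. Afterwards the bounds of Lemma 7 hold up to exponentially small errors.

The frequencies satisfy
$$\log L_{j+1}\le(1+\gamma/2)\log L_j+31C_3\ell_j .$$
Since $\ell_{j+1}=(1+\gamma)\ell_j$, this gives $\log L_j\le C\ell_j$, and hence $\operatorname{Lip}\mathcal U_j\le e^{C\ell_j}$.

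Finally fix $\bar\tau$. For large $j$, the times with $\tau\le\bar\tau$ precede $t_2$. There, by Proposition 6, the model differs from the parent's values at the origin by at most $C(\bar\tau)e^{-\kappa\ell}$. Also $|b'|+|\partial_tb'|\le C(\bar\tau)\sqrt\epsilon$. Together with (7.2) this proves (3.1), and completes the proofs of Proposition 3 and the Theorem. ∎
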